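\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
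\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Hom}{Hom}

\title{The Calder\'on problem for harmonic spinors\\ with Lipschitz metrics and bounded connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove uniqueness in the Calder\'on problem for twisted Dirac operators with rough coefficients in dimensions $n\ge3$. Suppose that two compact spin manifolds, with Lipschitz metrics and bounded measurable unitary connections of any rank, have equivalent MIT boundary conjugation maps on an open subset of the boundary. We show that the manifolds are conformally equivalent, and that the connections are gauge equivalent up to the flat line bundle which compares the spin structures. The only further assumption concerns one of the two metrics: on a connected dense open set meeting the measurement region, it must be locally conformal to a metric with log-Lipschitz first derivatives. In particular, no analyticity is needed. For the untwisted operator the spin structure is determined as well.
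\end{abstract}

\tableofcontents

\section{Introduction}

In its geometric form, Calder\'on's problem \cite{Cal} asks whether a compact Riemannian manifold can be recovered from the Cauchy data of its harmonic functions. For general manifolds of dimension $n\ge3$, the answer was long known only for real-analytic metrics \cite{LU,LTU}. The smooth case was recently settled in \cite{O1}, with data on an arbitrary open subset of the boundary. The method has been extended to connection Laplacians on the trivial bundle of rank two \cite{O2} and to magnetic Schr\"odinger operators \cite{CFKU}. These three works treat second-order operators with smooth metrics and smooth connections. Our subject is the Dirac operator, with a Lipschitz metric and a connection that need not be continuous.

Potentials in Euclidean Dirac systems have been recovered from partial data in \cite{ST}, and a manifold with a Dirac bundle has been recovered from boundary spectral data in \cite{KL}. The geometric problem at a single energy was formulated by Valero \cite{V25}, who introduced the boundary conjugation (BC) map and proved uniqueness for real-analytic data and non-zero mass. In \cite{V26} he treated harmonic spinors, for which only the conformal class can be recovered. For $n\ge3$, his theorem requires both metrics to be locally conformally real-analytic, and both connections to be real-analytic. That is the theorem we improve.

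Let $(M,g)$ be a compact spin manifold with boundary, with spinor bundle $\bS$, and let $E$ be a Hermitian bundle with a unitary connection $A$. Write $D$ for the twisted Dirac operator on $\bS\otimes E$, and $\gamma$ for Clifford multiplication. If $\nu$ is the inward unit normal, the projections $\bP^\pm=\frac12(1\pm i\gamma(\nu))$ split $\bS\otimes E$ over $\p M$ into subbundles $\bW^\pm$. A solution of $Du=0$ is uniquely determined by $\bP^+u|_{\p M}$, which can be prescribed freely. For an open set $\sU\subseteq\p M$, the local BC map is
\[
\Theta_{g,A,\sU}:\ \bP^+u|_{\p M}\longmapsto \bP^-u|_{\sU},\qquad Du=0,\quad \supp \bP^+u|_{\p M}\subset\sU .
\]
Two such maps are compared as in \cite{V26}; see Definition \ref{def:equiv}.

We call a point of $M$ \emph{regular} for a Lipschitz metric $g$ if, in some $C^{1,1}$ chart (or boundary chart) about it, $g$ is a positive Lipschitz multiple of a metric $g'$ with
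\begin{equation}\label{LL}
|\p g'(x)-\p g'(y)|\le C|x-y|\log\frac1{|x-y|},\qquad |x-y|\le\tfrac12 .
\end{equation}
Every point is regular for a $C^{1,1}$ metric. Harmonic coordinates show that every interior point is regular for a $C^{1,\alpha}$ metric with locally bounded Ricci curvature.

\begin{theorem}\label{main}
For $i=1,2$, let $M_i$ be a compact connected spin manifold with boundary, of dimension $n\ge3$, with a Lipschitz metric $g_i$ and a Hermitian bundle $E_i$ carrying a unitary connection $A_i$ of class $L^\infty$. Let the boundaries be identified along a non-empty open set $\sU$. Assume that the set of regular points of $g_1$ is connected, is dense in $M_1$, and meets $\sU$. If $\Theta_{g_1,A_1,\sU}$ and $\Theta_{g_2,A_2,\sU}$ are equivalent, then there exist:
\begin{enumerate}[\upshape(1)]
\item an orientation-preserving conformal diffeomorphism $\vp:(M_1,g_1)\to(M_2,g_2)$ with $\vp|_{\sU}=\id$, whose conformal factor is constant on $\sU$;
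\item a unitary isomorphism $\Phi_E:E_1\to\vp^*E_2\otimes L$ preserving the connections, where $L$ is the flat line bundle with holonomy in $\{\pm1\}$ defined by the difference between the spin structure of $M_1$ and the pullback of that of $M_2$.
\end{enumerate}
Here $\vp\in W^{2,q}$ and $\Phi_E\in W^{1,q}$ for all $q<\infty$, and both are smooth if the metrics and connections are smooth. For untwisted Dirac operators, $\vp$ preserves the spin structure.
\end{theorem}

Theorem \ref{main} contains \cite[Theorem 1.1(1)]{V26}. Besides removing analyticity, it identifies the flat connection on $L$, which is what gives the spin structure. Nothing is assumed about $g_2$ beyond Lipschitz continuity. In the H\"older scale this is the least regularity that guarantees unique continuation for second-order elliptic equations \cite{Plis}, and below it the local Calder\'on problem for the Laplacian has counterexamples \cite{DKN}. We do not settle the case of two arbitrary Lipschitz metrics. Condition \eqref{LL} is used only to construct the auxiliary negatively curved metric of Appendix \ref{app:A}. We also do not discuss surfaces, where the arguments of both appendices break down.

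The strategy comes from \cite{O1}. One attaches a common cap to the manifolds and continues a kernel which solves one equation in each variable. This kernel defines a transfer operator $T$ between local solutions, and one shows that $Tu(x)$ depends on smaller and smaller neighbourhoods of $x$. From \cite{O2} we take harmonic frames, coordinates given by real traces, and the use of an equation of conformal Killing type for the first moment of $T$. The role of negative curvature, and of the vector field that slides two points along the geodesic joining them, is explained in \cite{CFKU}. Matching points by the values of solutions goes back to \cite{LTU,LLS}.

In \cite{O1,O2,CFKU} the kernel is continued exactly to small distances from the diagonal. This requires the derivatives of the two metrics to be close, which cannot be arranged when $g_2$ is Lipschitz. We therefore allow $T$ exponentially small tails, and estimate it by the $L^2$ method of \cite{H65} for a pair of commuting operators. The difference of the two Dirac operators is slightly too large to be a perturbation in this estimate. It oscillates, however, and we remove its effect by averaging along the diagonal.

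Section \ref{sec:prelim} collects facts about a single Dirac operator. Section \ref{sec:proof} proves Theorem \ref{main}. In Sections \ref{sec:ext} and \ref{sec:map} we reduce it to a local statement, in Section \ref{sec:kernel} we construct $T$, and in Section \ref{sec:shrink} we show that $T$ is the identity. Two estimates used there are proved in Appendices \ref{app:A} and \ref{app:B}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Dirac operators of Lipschitz metrics and the BC map}

Let $N$ be the rank of $\bS\otimes E$. In a chart, with the orthonormal frame given by $g^{-1/2}$,
\begin{equation}\label{local}
D=a^j\p_j+V,\qquad a^j=(g^{-1/2})^{jk}\gamma_k,\qquad V\in L^\infty ,
\end{equation}
where the $\gamma_k$ are constant skew-Hermitian matrices with $\gamma_j\gamma_k+\gamma_k\gamma_j=-2\delta_{jk}$. The adjoint $D^*$ and the transpose $D^t$ have the same form. As an operator from $H^1$ to $H^{-1}$,
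\begin{equation}\label{square}
D^2=-\Delta_g+b\cdot\nabla+\dv(b'\,\cdot)+b'',\qquad b,b',b''\in L^\infty .
\end{equation}
If $q>n$, then $L^2$ solutions of $Du\in L^q$ lie in $W^{1,q}_{\rm loc}$, with the usual interior estimates. This remains true for elliptic operators with $a^j\in W^{1,q}$ and $V\in L^q$. The conformal covariance
\begin{equation}\label{conf}
D_{\Omega^2g}\,\Omega^{-(n-1)/2}=\Omega^{-(n+1)/2}D_g
\end{equation}
holds for positive $\Omega\in W^{1,q}$, and $D$ is natural under $W^{2,q}$ diffeomorphisms.

The MIT condition is elliptic. By the estimates of \cite{ADN} and a deformation to smooth coefficients, the map
\begin{equation}\label{MIT}
D:\{u\in W^{1,q}(M):\bP^+u|_{\p M}=0\}\to L^q(M),\qquad 2\le q<\infty,
\end{equation}
is Fredholm of index zero. If $A$ is unitary, Green's formula shows that an element of the kernel vanishes on $\p M$. Extension by zero and unique continuation (see \eqref{carl}) show that it vanishes. Thus $\Theta_{g,A,\sU}$ is defined on $H^{1/2}$ sections with compact support in $\sU$.

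\begin{definition}\label{def:equiv}
Two BC maps over $\sU$ are \emph{equivalent} if they are conjugate by $\hat F\otimes\chi$. Here $\hat F$ is induced by an isomorphism of the oriented orthonormal frame bundles over $\sU$ which matches the normals, $\chi:E_1|_\sU\to E_2|_\sU$ is unitary, and both are locally Lipschitz.
\end{definition}

\subsection{Weighted estimates}

We write $B_r=B(0,r)$ and $\ip y=(1+|y|^2)^{1/2}$, and $\|\cdot\|$ is the $L^2$ norm. An operator \eqref{local} is \emph{$\ve$-flat} on a set if $\|g_{jk}-\delta_{jk}\|_{C^{0,1}}+\|V\|_\infty\le\ve$ there. Given a function $\omega\ge1$ with $|\nabla\omega|\le C\omega^2$, put
\[
|U|_1=|\nabla U|+\omega|U|,\qquad \|U\|_1=\|\omega|U|_1\|,\qquad
\|G\|_*=\inf_{G=G_0+\dv G_1}\big(\|G_0\|+\|\omega G_1\|\big).
\]

\begin{lemma}\label{split}
Let $P$ be a strongly elliptic second-order operator in divergence form, with Lipschitz leading coefficients, and with coefficients of orders one and zero of size $O(\omega)$ and $O(\omega^2)$. Each $U\in H^1$ is a sum $U_1+U_2$ with $U_2\in H^2$ and $\|U_1\|_1+\|PU_2\|\le C\|PU\|_*$. The supports may be kept within distance $O(1/\omega)$ of $\supp U$.
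\end{lemma}

\begin{proof}
Choose the sign of $P$ so that its principal part is positive. For large $K$, the Lax--Milgram lemma solves $(P+K\omega^2)U_1=PU$, and testing with $\omega^2U_1$ gives $\|U_1\|_1\le C\|PU\|_*$. Then $P(U-U_1)=K\omega^2U_1$. Cutting off $U_1$ at scale $1/\omega$ preserves these bounds.
\end{proof}

Call a smooth function $\phi$ a \emph{Carleman weight} if $d\phi\ne0$ and $\phi''(\xi,\xi)+\phi''(\nabla\phi,\nabla\phi)>0$ whenever $\xi\perp\nabla\phi$ and $|\xi|=|\nabla\phi|$. This condition is invariant under inversions. H\"ormander's estimate \cite[Theorem 8.3.1]{H63}, with $\omega=\lambda$ large, reads $\lambda^{-1/2}\|v\|_1\le C\|e^{\lambda\phi}\Delta_ge^{-\lambda\phi}v\|$ for $v$ supported in a fixed compact set. It is uniform for $g$ near the Euclidean metric in $C^1$, hence in $C^{0,1}$ by approximation. By Lemma \ref{split} we may use $\|\cdot\|_*$ on the right, and by \eqref{square} we may then replace $\Delta_g$ by $D^2$. Since $\|e^{\lambda\phi}De^{-\lambda\phi}w\|_*\le C\lambda\|w\|$, we obtain
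\begin{equation}\label{carl}
\lambda^{1/2}\|e^{\lambda\phi}u\|\le C\|e^{\lambda\phi}Du\|
\end{equation}
for $\ve$-flat $D$ with $\ve$ small. As usual, \eqref{carl} implies unique continuation and H\"older propagation of smallness.

We fix a small number $\sigma=\sigma(n)\in(0,\frac1{10})$ and put $p=2-\sigma$. For $D$ defined on $B_{20}$, let $\cH$ be the space of bounded solutions of $Du=0$ on $B_{10}$, and set
\begin{equation}\label{norm}
\|u\|_{x,s}=\sup_{y\in B_{10}}|u(y)|\exp\big(-(|y-x|/s)^p\big),\qquad x\in B_6,\quad 0<s\le1 .
\end{equation}

\begin{lemma}\label{solve}
Let $D$ be $\ve$-flat on $B_{20}$, with $\ve$ small. The equation $Dv=F$ has a solution on $B_{10}$, linear in $F$, with $\|v\|_{x,s}\le Cs^{-C}\|F\|_{x,s}$.
\end{lemma}

\begin{proof}
Use $(y-x)/s$ as the variable, and call it $y$. Then $|g_{jk}-\delta_{jk}|+\ip y|\p g|\le C\ve$. Put $\phi=\ip y^p$, $a=\ip y^{-\sigma}$ and $\omega=a\ip y$, so that $\phi''\ge ca$ and $|\phi'''|\le C\sigma a/\ip y$. We have $e^\phi\p_jg^{jk}\p_ke^{-\phi}=S+T+O(\ve a)$, where
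\[
S=\p_jg^{jk}\p_k+g^{jk}\phi_j\phi_k,\qquad T=-2g^{jk}\phi_j\p_k-\textstyle\sum_j\phi_{jj}.
\]
For real $w$ with compact support, integration by parts gives
\[
\ip{Sw,Tw}=2\int\big(\phi''(\nabla w,\nabla w)+\phi''(\nabla\phi,\nabla\phi)w^2\big)+O(\sigma+\ve)\int a|w|_1^2 .
\]
Since $\dv(a^2y)\ge a^2$, the first integral also controls $\int a^2w^2$. Thus $\|\sqrt a\,|w|_1\|\le C\|(S+T)w\|$. As in the derivation of \eqref{carl}, this gives $\|w\|\le Cs^{-C}\|e^\phi D^*e^{-\phi}w\|$. By duality, the minimal solution of $Dv=F$ on the original ball $B_{15}$, with $F$ extended by zero, satisfies $\|e^{-\phi}v\|\le Cs^{-C}\|e^{-\phi}F\|$. Interior estimates on balls of radius $c/\omega$ give the pointwise bound.
\end{proof}

Lemma \ref{solve} provides linear Runge approximation operators. Let $u$ solve $Du=0$ near the support of a cutoff $\psi$ which equals $1$ on $B(x,R)$. Solving $Dv=D(\psi u)$, we get
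\begin{equation}\label{runge}
\cA u:=\psi u-v\in\cH,\qquad |v(y)|\le Cs^{-C}\exp\Big(\frac{|y-x|^p-R^p}{s^p}\Big)\sup\big(|d\psi||u|\big).
\end{equation}

\subsection{Expansions of harmonic spinors}

Solutions need not be differentiable, but they have expansions of the kind found in \cite{Bers}. Let $\cP_k$ be the space of homogeneous polynomial solutions of $\gamma_j\p_jP=0$ of degree $k$.

\begin{lemma}\label{taylor}
Fix an integer $M$, and let $D$ be $\ve$-flat on $B_{20}$ with $\ve\le\ve(M)$. For $x\in B_6$ and $0<r<1$, put $z=g(x)^{1/2}(y-x)/r$. There are linear maps $R_x:\cP_k\to\cH$, $k\le M$, measurable in $x$, with the following properties.
\begin{enumerate}[\upshape(a)]
\item $\|R_xP-P(z)\|_{x,r}\le C\ve r|P|$, and $\|R_xP\|_{x,s}\le C(s/r)^k|P|$ for $s\le r^{1/2}$.
\item Each $u\in\cH$ equals $\sum_{k\le M}R_xP_k+u'$, where $|P_k|\le C\|u\|_{x,r}$ and $\|u'\|_{x,s}\le C(s/r)^M\|u\|_{x,r}$ for $s\le r/2$.
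\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_x=a^j(x)\p_j$ and $t=|y-x|$. On each annulus $t\sim2^j$, measure solutions in the scale-invariant $W^{1,q}$ norm and right-hand sides in the averaged $L^q$ norm, with $q>n$. For non-integer $m>0$, the operator $D_x$ has a right inverse taking right-hand sides of size $t^{m-1}$ to solutions of size $t^m$. Its kernel is the fundamental solution minus its Taylor polynomial of degree $\lfloor m\rfloor$ at $x$.

For $P\in\cP_k$ we have $|D(P(z))|\le C\ve(t/r)^k|P|$. Use $m=k+\frac12$ on $\{t\le r\}$ and $m=k+\frac32$ on $\{t>r\}$, and treat $D-D_x$, cut off outside $B_{15}$, by a Neumann series. This yields a solution $R_xP$ with
\[
|R_xP-P(z)|\le C\ve\,t\,(t/r)^k\max\{(t/r)^{1/2},(r/t)^{1/2}\}|P|,
\]
which proves (a).

Suppose that a solution $u$ is bounded and $O((t/r)^{k-1/2})$ on $B(x,r)$. Then $D_xu$ is also $O((t/r)^{k-1/2})$. Subtracting a function of size $(t/r)^{k+1/2}$, we obtain a bounded solution of $D_x$ on $B(x,r/2)$. If $P_k$ is the term of degree $k$ in its Taylor series, then $u-R_xP_k=O((t/r)^{k+1/2})$. Induction on $k$ proves (b).
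\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Extending the manifolds}\label{sec:ext}

We first show that the boundary metrics are conformal. Fix $x\in\sU$, and take half-space coordinates with $\p_n=\nu$ at $x$ and a frame in which $\bP^\pm$ are constant. Let $u^0$ be a decaying solution of the frozen equation such that the Fourier transform of $\bP^+u^0|_{x_n=0}$ lies in $C_c^\infty(\R^{n-1}\setminus0)$. Then $\bP^-u^0|_{x_n=0}$ is obtained from it by the multiplier $\gamma(\xi)/|\xi|$. After a fixed cutoff, $u^0(\cdot/r)$ solves $Du=0$ up to $O(r^{n/2})$ in $L^2$, while its trace has $H^{1/2}$ norm comparable to $r^{n/2-1}$. Correct it using \eqref{MIT} and let $r\to0$. It follows that $\hat F$ conjugates $\gamma_1(\xi)/|\xi|_1$ to $\gamma_2(\xi)/|\xi|_2$. The isometry of cotangent spaces inducing $\hat F$ therefore maps every $\xi\in T_x^*\sU$ to a positive multiple of itself, and so it is a scalar on $T^*_x\sU$.

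Now work near a regular point of $\sU$. Rescale the metrics by Lipschitz factors so that $g_1$ satisfies \eqref{LL} there and the two boundary metrics agree. By \eqref{conf}, the Cauchy data now correspond under $k\,\hat F\otimes\chi$, where $k$ is a positive Lipschitz function. Extend $k$ to $M_2$ and replace $D_2$ by $k^{-1}D_2k$. This adds $d\log k$ to the connection, whose parallel transport remains unitary up to a positive factor.

Take half-space charts that agree on $\sU$. If $v(x')$ is a Lipschitz inward vector field and $\chi_t$ is a mollifier, then $x\mapsto(x',0)+x_n(\chi_{x_n}*v)(x')$ is a $C^{1,1}$ change of coordinates with normal derivative $v$. We use such a change on $M_2$ to arrange $g_1=g_2$ as matrices on $\{x_n=0\}$. We also choose Lipschitz frames in which $\hat F\otimes\chi$ is the identity.

Attach to both manifolds the cap $W=\{-\psi(x')<x_n<0\}$, where $\psi$ is a small smooth bump which is positive exactly on a ball. On $W$ use an extension of $g_1$ satisfying \eqref{LL}, and the trivial connection. We obtain manifolds $\tilde M_i$ with Lipschitz metrics and bounded connections. The regular interior points of $\tilde M_1$ form a connected dense set.

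\begin{proposition}\label{cap}
The maps \eqref{MIT} on $\tilde M_1$ and $\tilde M_2$ are invertible, and $D_1^{-1}F=D_2^{-1}F$ on $W$ for all $F\in C_c^\infty(W)$.
\end{proposition}

\begin{proof}
Let $u$ solve $D_1u=F$ on $\tilde M_1$ with the MIT condition. Then $\bP^+u|_{\p M_1}$ is supported in $\supp\psi$. The harmonic spinor on $M_2$ with these data has the same trace as $u$ on $\supp\psi$. It therefore joins with $u|_W$ to give a solution on $\tilde M_2$. The same holds with the indices exchanged. The problem on $\tilde M_1$ is invertible because its connection is unitary. Taking $F=0$ and using unique continuation, we see that the problem on $\tilde M_2$ is injective, hence invertible.
\end{proof}

Thus the Green's kernels $G_i$ agree on $W\times W$. Off the diagonal they solve $D_{i,x}G_i=D^t_{i,y}G_i=0$. Since $D_i^{-1}$ maps $L^2$ to $L^{2n/(n-2)}$, its $L^2$ norm between balls of radius $t$ is $O(t)$. Interior estimates in each variable then give, locally in the interior,
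\begin{equation}\label{green}
|G_i(x,y)|\le C|x-y|^{1-n}.
\end{equation}

Fix a ball $W_0\Subset W$. A \emph{source pair} is a pair $(u_1,u_2)=(D_1^{-1}F,D_2^{-1}F)$ with $F\in C_c^\infty(W_0)$. We call its entries source solutions.

\begin{lemma}\label{sep}
The following hold on either manifold.
\begin{enumerate}[\upshape(a)]
\item Source solutions take arbitrary values at any two distinct points, subject only to $\bP^+u=0$ at boundary points.
\item Let $x\notin\overline{W_0}$ be an interior point, and let $\Psi$ be a matrix of source solutions which is invertible at $x$. For each source solution $u$, the function $U=\Psi^{-1}u$ is in $W^{2,q}$ near $x$ for all $q<\infty$. Its $1$-jet at $x$ is arbitrary, subject only to $a^j\Psi\,\p_jU=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\ell$ be a combination of values at the two points which annihilates all source solutions. For $q>n$, the functional $\ell\circ D^{-1}$ is given by some $v\in L^{q'}$. This $v$ vanishes on $W_0$ and solves the transposed equation away from the two points. Hence $v=0$, and $\ell$ vanishes on the whole domain of \eqref{MIT}.

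(b) The equation $a^j\Psi\p_jU=0$ has coefficients in $W^{1,q}$, which gives the regularity. Let $B$ be a small ball about $x$, and suppose that $\phi\in L^2(B)$ annihilates all source solutions. Then $v=(D^{-1})^t\phi$ vanishes on $W_0$, hence outside $B$. So $\phi=D^tv$ annihilates all solutions defined near $\overline B$. Source solutions therefore have the same $1$-jets as local solutions. On small balls, local solutions approximate every affine solution of the frozen equation, so these jets fill the stated space.
\end{proof}

Suppose that $x=0$, $g_{jk}(0)=\delta_{jk}$ and $\Psi(0)=1$. The matrices
\begin{equation}\label{Zj}
Z_j(y)=y_j+\tfrac1n\gamma(y)\gamma_j
\end{equation}
solve the flat equation, and $\tr Z_j=N(1-\frac1n)y_j$. By Lemma \ref{sep} there are matrices $\Psi U_j$ of source solutions with $dU_j(0)=dZ_j$. Then $X=(\re\tr U_j)_{j\le n}$ is a $W^{2,q}$ chart near $0$.

\subsection{Constructing a conformal map from source solutions}\label{sec:map}

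Consider the pairs $(x_1,x_2)\in\tilde M_1\times\tilde M_2$ for which there is $c>0$ such that
\begin{equation}\label{match}
|u_2(x_2)|=c\,|u_1(x_1)|\quad\text{for all source pairs.}
\end{equation}
By Lemma \ref{sep}(a), this set is compact, $c$ is continuous on it, and it is the graph of a homeomorphism $\vp$ between compact subsets of $\tilde M_1$ and $\tilde M_2$. Counting dimensions shows that $\vp$ takes interior points to interior points and boundary points to boundary points. At interior points, $u_2\circ\vp=Ju_1$ defines a continuous bundle isomorphism $J$. On $W$, both $\vp$ and $J$ are the identity.

If $\Psi_i$ and $X_i$ are formed from the same sources on the two manifolds, then
\begin{equation}\label{charts}
\Psi_2\circ\vp=J\Psi_1,\qquad X_2\circ\vp=X_1
\end{equation}
on the domain of $\vp$. We may arrange that $X_1$ is a chart, or that $X_2$ is a chart. Hence near interior points outside $\overline{W_0}$, the maps $\vp$ and $\vp^{-1}$ are restrictions of $W^{2,q}$ maps, and $J$ is the restriction of a $W^{1,q}$ map.

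We call $(\vp,J)$ an \emph{equivalence} on an open set if $\vp^*g_2=\Omega^2g_1$ there and $J_0=\Omega^{(n-1)/2}J$ is parallel, commutes with Clifford multiplication, and is a positive multiple of a unitary map. Both spinor bundles are taken here with the metric $\vp^*g_2$.

\begin{lemma}\label{equiv}
Let $\Xi$ be a $W^{2,q}$ embedding of a ball in $\tilde M_1^{\rm int}\setminus\overline{W_0}$ into $\tilde M_2^{\rm int}\setminus\overline{W_0}$. Let $J\in W^{1,q}$ be invertible, with $u_2\circ\Xi=Ju_1$ for all source pairs. If $(\Xi,J)$ is an equivalence on a non-empty open subset, then it is an equivalence on the ball.
\end{lemma}

\begin{proof}
By Lemma \ref{sep}(b), the two equations for $\Psi_i^{-1}u_i$ allow the same differentials at each point. Thus, after pulling back by $\Xi$, we have $D_2J=J'D_1$ with $J'$ invertible. Taking determinants of the principal symbols shows that $\Xi$ is conformal. By \eqref{conf} we may assume that the metrics agree, and then $D_2J_0=J_1D_1$. This means that
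\[
\gamma(\xi)J_0=J_1\gamma(\xi)\quad\text{for all }\xi,\qquad \textstyle\sum_j\gamma_j\nabla_jJ_0=0 .
\]
By the first identity $J_0$ commutes with the even Clifford algebra, and hence so does $\nabla_jJ_0$. The commutant is $1\otimes\Hom(E_1,E_2)$ for odd $n$. For even $n$ one adds $\Gamma\otimes\Hom(E_1,E_2)$, where $\Gamma$ is the volume element. The $\gamma_j$, together with the $\gamma_j\Gamma$ when $n\ge4$ is even, are linearly independent. So the second identity gives $\nabla J_0=0$. The remaining properties of $J_0$ are preserved by parallel transport.
\end{proof}

The following local statement is proved in the next two subsections.

\begin{theorem}\label{localthm}
Let $O\supseteq W$ be a connected open subset of $\tilde M_1^{\rm int}$ on which $(\vp,J)$ is an equivalence. Let $x^*\in\p O$ be a regular interior point on the boundary of a coordinate ball contained in $O$. Then $(\vp,J)$ extends to an equivalence near $x^*$.
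\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Take $O$ maximal. If $\p O$ contained a regular interior point, a small ball in $O$ would touch $\p O$ at such a point, contrary to Theorem \ref{localthm}. So $O$ contains all regular interior points, and it is dense. Thus $\vp$ is defined on all of $\tilde M_1$, and by \eqref{charts} and Lemma \ref{equiv} it is an equivalence on the whole interior. The image of the interior is open and closed in $\tilde M_2^{\rm int}$, so $\vp$ is onto. Being the identity on $W$, it preserves orientation and maps $M_1$ onto $M_2$.

Return to the original metrics and connections on $M_i$. This only multiplies source solutions by positive Lipschitz functions. The connections are now unitary, so $J_0$ is a constant multiple of a unitary map. Hence $c$ in \eqref{match} is a constant multiple of $\Omega^{-(n-1)/2}$. Equivalence of the BC maps gives $u_2=(\hat F\otimes\chi)u_1$ on all of $\sU$. Therefore $\vp=\id$ and $c=1$ on $\sU$, which proves (1).

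Since $c$ is bounded above and below, $\vp$ is bi-Lipschitz. Applying \eqref{match} to a source pair that does not vanish at a given point, we get $\Omega\in W^{1,q}(M_1)$. The transformation law of the Christoffel symbols gives $\vp\in W^{2,q}(M_1)$, and $\nabla J_0=0$ gives $J_0\in W^{1,q}(M_1)$. For smooth data, the transformation law of the Schouten tensor expresses $\nabla^2\Omega$ through $\vp$, $\Omega$ and their first derivatives, and smoothness follows by iteration.

Finally, $\vp^*\bS_2\cong\bS_1\otimes L$ as Clifford modules with connection. By Schur's lemma, $J_0$ is a constant multiple of $\id\otimes\Phi_E$ with $\Phi_E$ as in (2). In the untwisted case $\Phi_E$ is a non-zero parallel section of $L$. Then $L$ has trivial holonomy, so the spin structures agree.
\end{proof}

\subsection{Mixed Green's kernels and the transfer operator}\label{sec:kernel}

We need a version of the product continuation of \cite{O1} that allows small errors. Consider a sequence of pairs $(D_1,D_2)$ which, on each bounded subset of $\R^n$, are $\ve$-flat with $\ve\to0$. Consider also a sequence of numbers $\iota\in[0,1]$. We suppress the index, and statements refer to all sufficiently late terms. A sequence of functions is \emph{negligible} if on each compact set its $L^2$ norm is $O(\iota^c)$ for some $c>0$. An \emph{approximate joint solution} is a sequence $K(x,y)$, bounded in $L^2_{\rm loc}$, such that $D_{2,x}K$ and $D^t_{1,y}K$ are negligible. We identify sequences whose difference is negligible. When $\iota=0$, everything is exact.

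Both operators have uniformly bounded right inverses on bounded sets. So on a relatively compact product, projecting onto the solutions in each variable turns $K$ into an exact joint solution with a negligible change. Approximate joint solutions which agree on overlaps can be patched by a partition of unity. Propagation of smallness in each variable gives an \emph{identity principle}: two approximate joint solutions on a connected open set agree if they agree on a non-empty open subset.

The next lemma rests on the classical method of common orthogonal bases; see \cite{Zer,O1}.

\begin{lemma}\label{cross}
Let $X_0,X_*\subset X_1$ and $Y_0,Y_*\subset Y_1$ be bounded open sets. Suppose that solutions of $D_2u=0$ and $D_1^tv=0$ satisfy, in $L^2$ norms,
\[
\|u\|_{X_*}\le C\|u\|_{X_0}^{\theta_1}\|u\|_{X_1}^{1-\theta_1},\qquad
\|v\|_{Y_*}\le C\|v\|_{Y_0}^{\theta_2}\|v\|_{Y_1}^{1-\theta_2},\qquad \theta_1+\theta_2>1 .
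\]
If $K$ is an approximate joint solution near the closure of $(X_0\times Y_1)\cup(X_1\times Y_0)$, then there is one on $X_*\times Y_*$ which agrees with $K$ on the intersection with $X_0\times Y_0$.
\end{lemma}

\begin{proof}
Apply the spectral theorem to the form $\|u\|^2_{X_0}$ on the $L^2$ solutions in $X_1$. This gives subspaces $H_k$, $k\ge0$, orthogonal for both norms, on which $\|u\|_{X_0}\sim2^{-k}\|u\|_{X_1}$. Define $H'_l$ in the same way. Let $K_{kl}\in H_k\otimes H_l'$ be the orthogonal projection of $K$ in $L^2(X_0\times Y_0)$. By hypothesis, the part of $K$ orthogonal to $\bigoplus_{k,l<m}H_k\otimes H'_l$ has norm at most $C(2^{-m}+\iota^c)$ in that space. Keep only the terms with $2^{-\max(k,l)}\ge\iota^c$. Their sum differs negligibly from $K$ on $X_0\times Y_0$, and
\[
\|K_{kl}\|_{X_*\times Y_*}\le C\,2^{k(1-\theta_1)+l(1-\theta_2)-\max(k,l)}.
\]
These bounds are summable.
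\end{proof}

\begin{lemma}\label{sweep}
Let $R>1$ and $0<c_0<1$. Put $Z=\{1\le|x|,|y|\le R\}$, $\hat x=x/|x|^2$, and
\[
Q(x,y)=|\hat x-\hat y|^2+\tfrac1{100}c_0^2\big(|\hat x|^2+|\hat y|^2\big).
\]
An approximate joint solution given near $\p Z\cap\{Q\ge c_0^2\}$ extends to a neighbourhood of $Z\cap\{Q\ge c_0^2\}$. This set contains all points of $Z$ with $|x-y|\ge c_0|x||y|$.
\end{lemma}

\begin{proof}
On $Z\cap\{Q\ge c_0^2\}$, neither partial gradient of $Q$ vanishes. We first extend across a level set from the side where $Q$ is larger. Centre the coordinates $\hat x,\hat y$ at a point of the level set. Then
\[
Q-Q(0)\ge l_1(\hat x)+l_2(\hat y)+3c(|\hat x|^2+|\hat y|^2)
\]
with non-zero linear forms $l_i$ and $c>0$. In a small ball of radius $r$, and for $0<t\ll cr^2$, put
\[
X_0=\{l_1+2c|\hat x|^2>t\},\qquad X_1=\{l_1+2c|\hat x|^2>-t\}.
\]
Let $X_*$ be a thin neighbourhood of a segment from $0$ into $X_0$ in the direction $\nabla l_1$. Define $Y_0,Y_1,Y_*$ likewise. The closed cross then lies in $\{Q>Q(0)\}$.

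Let $\phi=l_1+c|\hat x|^2$. For small $c'>0$, the function $\phi-c'\phi^2$ is strictly convex, and so it is a Carleman weight. Apply \eqref{carl} to a solution cut off just inside $\p X_1$ and just inside $X_0$. Up to arbitrarily small errors, we have $\phi\le t$ where the cutoff varies in $X_0$, $\phi\le-t$ where it varies elsewhere, and $\phi\ge0$ on $X_*$. Optimizing in $\lambda$ gives the inequality of Lemma \ref{cross} with $\theta_1$ close to $(1+c't)/2>\frac12$. The same holds in $y$. We obtain an extension to $X_*\times Y_*$. The identity principle along the segment from $X_0\times Y_0$ to $0$ shows that it agrees with the given solution on $\{Q>Q(0)\}$ near $0$.

Now lower the level continuously, starting from $\max_ZQ$. At level points inside $Z$ use the local extension, and at level points on $\p Z$ use the given solution. Since both partial gradients are non-zero, the upper side of the level set near a point of $\p Z$ contains points outside $Z$. The identity principle therefore makes all these choices compatible. By compactness the level can be lowered past $c_0^2$.
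\end{proof}

We return to Theorem \ref{localthm}. On $O\times O$, the kernel $G_1$ transported by the equivalence and the kernel $G_2$ solve the same equations off the diagonal. They agree on $W\times W$, so they agree on $O\times O$. Hence there is a joint solution $K(x,y)$, with $x\in\tilde M_2$, $y\in\tilde M_1$ and $x\ne\vp(y)$, given by
\begin{equation}\label{mixed}
K(x,y)=
\begin{cases}
J(\vp^{-1}x)\,G_1(\vp^{-1}x,y),& x\in\vp(O),\\
G_2(x,\vp y)\,\Omega(y)^{n-1}J(y),& y\in O.
\end{cases}
\end{equation}
The kernels in \eqref{mixed} refer to Riemannian volume. In coordinates we absorb the density into them.

Choose a chart and a conformal representative $g=g_1$ satisfying \eqref{LL} near $x^*$, and write $D=D_1$. Choose $\Psi=\Psi_1$, $U_j$ and $X_1$ at $x^*$ as after \eqref{Zj}. Differentiating \eqref{charts} on the ball touching $x^*$ shows that $X_2$ is also a chart. So $\Xi=X_2^{-1}\circ X_1$ and $J=(\Psi_2\circ\Xi)\Psi^{-1}$ extend $\vp$ and $J$ to a neighbourhood of $x^*$. After a constant rescaling of $g_2$ and constant changes of coordinates and frame, we may assume that $d\Xi=1$, $J=1$ and $a_1^j=a_2^j=\gamma_j$ at $x^*$. The substitution $v\mapsto J^{-1}(v\circ\Xi)$ turns $D_2v=0$ into an equation $\hat Dv=0$, where
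\begin{equation}\label{hatD}
\hat D=D+\sum_{j<n}f^j\,\Psi\p_j\Psi^{-1},\qquad f^j\in W^{1,q},\quad f^j(x^*)=0 .
\end{equation}
Indeed, both equations annihilate $\Psi$, and we multiply the new one on the left so that its coefficient of $\p_n$ is $a^n$.

\begin{proposition}\label{transfer}
Let $q>n$ and $\ve,\rho_0>0$, with $\rho_0$ small. After a dilation about $x^*$, and a translation placing $x^*$ at $2e_n$, the following hold.
\begin{enumerate}[\upshape(a)]
\item On $B_{20}$, the operators $D$ and $D_2$ are $\ve$-flat, and $g$ satisfies \eqref{LL} with constant $\ve$. The functions $f$, $\Psi-1$, $d\Xi-1$ and $dU_j-dZ_j$ have $W^{1,q}$ norm at most $\ve$.
\item There is a linear map $T$ from $\cH$ to the solutions of $\hat Dv=0$ on $B_6$, with $Tu=u$ on $\overline{B_1}$ and
\[
|Tu(x)-u(x)|\le\tfrac13\rho_0\sup_{B(x,\rho_0)}|u|,\qquad x\in B_6 .
\]
\item $Tu_1=J^{-1}(u_2\circ\Xi)$ for all source pairs. In particular,
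\begin{equation}\label{gauge}
T\Psi=\Psi,\qquad \re\tr\big(\Psi^{-1}(T-1)(\Psi U_j)\big)=0 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Take a sequence of dilations with factors tending to infinity, and rescale $U_j$ so as to keep its differential. Then (a) holds eventually. By \eqref{green}, the rescaled kernels \eqref{mixed} form an approximate joint solution with $\iota=0$ on $\{x\ne y,\ \min(x_n,y_n)<2\}$.

We claim that there is $R_1$ such that, for every $t\ge1$, the kernel extends near $\{|x|=R_1t\}\times\overline{B_t}$. Take $Y_1=B_{2t}$, $Y_*=B_{3t/2}$ and $Y_0=Y_1\cap\{y_n<-t\}$. Propagation of smallness gives an exponent $\theta_2>0$ independent of $t$. Let $A_i=\{2^{-i}R_1t<|x|<2^iR_1t\}$ with $R_1=2^{m+2}$, and take $X_*=A_1$, $X_1=A_m$ and $X_0=X_1\cap\{x_n<-|x|/2\}$. Propagation of smallness on each dyadic annulus gives
\[
\|u\|_{A_i}\le C\|u\|_{X_0}^{\theta_0}\|u\|_{A_{i+1}}^{1-\theta_0},\qquad i<m,
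\]
with $\theta_0$ depending only on $n$. Hence $\theta_1=1-(1-\theta_0)^{m-1}$ is admissible, and Lemma \ref{cross} applies for large $m$. The same argument works with the variables exchanged. These extensions agree with the original kernel by the identity principle.

Given $c_0$, take $t=3/c_0$ and $R=R_1t$. Since $Q<c_0^2$ when $|x|,|y|\ge t$, Lemma \ref{sweep} applies. For small $c_0$ we obtain a bounded sequence of exact joint solutions on $\{x,y\in B_8:|x-y|>\rho_0/8\}$. Any subsequential limit of $K-G_1$ is a joint solution of the flat equations which vanishes for $x\in B_1$. Hence $K-G_1\to0$ locally uniformly. Define
\[
Tu(x)=J(x)^{-1}\int K(\Xi(x),y)\,D(\psi u)(y)\,dy ,
\]
where $\psi$ is supported in $B(x,\rho_0)$ and equals $1$ on $B(x,\rho_0/2)$. The equation in $y$ makes this independent of $\psi$, and the equation in $x$ then gives $\hat DTu=0$. Since $u(x)=\int G_1(x,y)D(\psi u)(y)\,dy$, we obtain (b). The two sides of the first identity in (c) solve $\hat Dv=0$ and agree on $B_1$, so they are equal. Finally, \eqref{gauge} follows from the definitions of $J$ and $\Xi$.
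\end{proof}

\subsection{The transfer operator is the identity}\label{sec:shrink}

Parameters are chosen in the following order. First $\delta>0$ is small in terms of $n$, and $q$ is defined by $\theta:=1-n/q=1-\delta^4$. Then $\ve$ is small, then $h$ is restricted to be small, and $\rho_0$ is chosen last. Constants in exponents of $h$ depend only on $n$. Other constants may also depend on $N$, $\delta$ and the constant in \eqref{green}. We write $\tau=\log(1/h)$.

We measure $T-1$ at the point $x$ and the scale $r$ by
\[
\cN(x,r)=\sup\big\{|Tu(x)-u(x)|:\ u\in\cH,\ \|u\|_{x,r}\le1\big\}.
\]
This is non-increasing in $r$. We say that $T$ is \emph{$r$-local at $x$} if $\cN(x,r)\le r^{9/10}$; it is then $r'$-local for all $r'\ge r$. By Proposition \ref{transfer}, $T$ is $\rho_0$-local on $B_6$, and $r$-local on $\overline{B_1}$ for every $r$.

We shall improve the scale using three results. The first concerns tail estimates of the form
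\begin{equation}\label{tail}
|Tu(x)|\le A\Big(\sup_{B(x,R)}|u|+e^{-\Lambda}\sup_{B_{10}}|u|\Big),\qquad u\in\cH,\quad A\ge1 .
\end{equation}

\begin{lemma}\label{tailstep}
Let $\eta=\delta^3/2000$, $s\le10^{-4}$, $\Lambda\ge s^{-4}$, $|x_0|\le4$ and $|x_*-x_0|=4s$. Suppose that \eqref{tail} holds with $R=\eta s$ on $B(x_0,2000s)$, and with $R=10^{-9}\eta s$ on $B(x_*,2s)$. Then it holds with $R=10^{-3}\eta s$ on $B(x_0,2s)$, with $(A,\Lambda)$ replaced by $(CA,cs^2\Lambda)$.
\end{lemma}

\begin{proof}
It suffices to find $C$ and $c$ for the late terms of any sequence of such data with $\ve\to0$. Put $\iota=e^{-s^2\Lambda}$, and rescale so that $x_*=0$ and $s=1$. The rescaled maps $\Xi$ and $J$ tend to the identity, and we use them to regard $Tu$ as a solution of $D_2$.

Suppose that $|x-y|>\eta$ with $x,y\in B_{1001}$, or that $|x|<2$ and $|x-y|>10^{-9}\eta$. Near $(x,y)$ define
\[
K(x',y')=A^{-1}\,T\big[\cA\,G_1(\cdot,y')\big](x') .
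\]
Here $G_1$ is the rescaled kernel, and $\cA$ is the operator \eqref{runge} with weight $\Lambda|\cdot-x|^p/1000$ in the original coordinates. Its cutoff vanishes near $y$ and equals $1$ on a ball slightly larger than the one in \eqref{tail}. On the smaller ball $\cA$ has error $O(\iota^c)$, and its norm is $O(e^{\Lambda/2})$. By \eqref{green} and \eqref{tail}, these joint solutions are bounded and agree on overlaps up to negligible terms. In the same way, for bounded $u\in\cH$,
\begin{equation}\label{repr}
A^{-1}Tu(x)=\int K(x,y)D(\psi u)(y)\,dy
\end{equation}
up to a negligible term when $|x|<2$. Here $\psi$ is supported in $B(x,10^{-3}\eta)$ and equals $1$ on the ball of half that radius.

Apply Lemma \ref{sweep} with $R=1000$ and $c_0=2\cdot10^{-6}\eta$. A point of $\p Z$ with $Q\ge c_0^2$ has $|x-y|\ge0.98\,c_0|x||y|$, so $K$ is defined near it. Thus $K$ extends to all points with $1\le|x|,|y|\le7$ and $|x-y|\ge10^{-4}\eta$. On the connected set $\{\frac32<|x|<\frac{13}2\}$, the right side of \eqref{repr} is independent of $\psi$ and solves $D_2v=0$, up to negligible terms. By propagation of smallness, \eqref{repr} holds throughout this set, which contains $\overline{B(x_0,2)}$. Using exact local representatives of $K$ and interior estimates, we obtain the pointwise bound.
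\end{proof}

The other two results are proved in the appendices. In both, $\chi_r=r^{-n}\chi(\cdot/r)$, where $\chi\in C_c^\infty(B_1)$ is a fixed function with integral one and sufficiently many vanishing moments.

\begin{proposition}\label{propA}
Let $|x_0|\le4$ and $\tau^{-1}\le b\le\frac18$. Let $(t',t_n)$ be the components of $(x-x_0)/b$ in some orthonormal basis, and put
\[
\mu(x)=1-\delta t_n+\delta^2\big(\tfrac14t_n^2-\tfrac18|t'|^2+\tfrac1{16}\big),\qquad \rho_1=h^{1+\delta^2/40}.
\]
Suppose that $|f|\le h^{1-12\delta}$ and $|\chi_r*f|\le h^{3/2}$ on $B(x_0,4b)$, where $r=h^{1-11\delta}$. Let $|x_1-x_0|\le\delta^{3/2}b$, let $u\in\cH$ satisfy $\|u\|_{x_1,\rho_1}\le1$, and let $\phi\in C_c^\infty(B(x_1,h^2))$ satisfy $\|\phi\|\le1$. Then there is a solution on $B(x_0,\frac52b)\times B(x_0,\frac52b)$ of
\[
\hat D^t_xw=\phi(x)\otimes u(y),\qquad D_yw=0,
\]
such that, for $b\le|x-x_0|\le2b$, we have $|w(x,\cdot)|\le\exp(h^{-2})$ and
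\begin{equation}\label{wbound}
|w(x,y)|\le h^{-C}\exp\big((|x-y|/h^{\mu(x)+\delta^2/40})^p\big)\quad\text{when }|x-y|\le3\delta^2b .
\end{equation}
\end{proposition}

\begin{proposition}\label{propB}
Let $B\subset B_5$ be a ball of radius at least $\tau^{-2}$, and let $h^{1+\delta}\le r\le h^{1-11\delta}$. Suppose that $\cN(\cdot,r)\le h^{4/5}$ and $\cN(\cdot,h^{\delta^3}r)\le h^{-1/\delta}$ on $B$.
\begin{enumerate}[\upshape(a)]
\item On the concentric ball $\frac12B$ we have $|\chi_r*f|\le h^{3/2}$ and $|f|\le Cr^\theta$.
\item If also $|f|\le\ve r$ on $B$, and $B'\subset\frac12B$ is a ball with one eighth of the radius of $B$, then
\[
\sup_{\frac12B}\cN(\cdot,r)\le C\sup_{B'}\cN(\cdot,r)+Cr^\theta .
\]
\end{enumerate}
\end{proposition}

\begin{lemma}\label{step}
Let $v$ be a convex decreasing $C^{1,1}$ function on $[\frac12,5]$, with $\min v$ sufficiently large, such that
\begin{equation}\label{barrier}
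|v''|+|v'|\le\delta\,(v')^2/1000,\qquad 0<|v'|\le\delta e^v .
\end{equation}
Suppose that $T$ is $\exp(-e^{v(|x|)})$-local at $x$ whenever $\frac12\le|x|\le5$. Then the same holds with $v+\delta^3$ in place of $v$ whenever $1\le|x|\le4$.
\end{lemma}

\begin{proof}
Fix $x_0$ with $1\le|x_0|\le4$. Put $\tau=e^{v(|x_0|)}$, $h=e^{-\tau}$ and $b=\delta/|v'(|x_0|)|$, so that $\tau^{-1}\le b\le\delta^2/1000$. Let $t_n$ be the coordinate in the direction $e=x_0/|x_0|$. By \eqref{barrier} and Taylor's formula,
\begin{equation}\label{old}
T\text{ is }h^{\exp(-\delta t_n-\delta^3)}\text{-local at each }x\in B(x_0,8b).
\end{equation}

\emph{Step 1: tails.} Let $2b/\delta\le s\le10^{-4}$. On $B(x_0-4se,2s)$, convexity gives $v\ge v(|x_0|)+4$, so $T$ is $h^{10}$-local there. This implies \eqref{tail} on that ball with $R=10^{-9}\eta s$, $A=2$ and $\Lambda=h^{-5}$. Provided $\rho_0\le10^{-4}\eta$, we can apply Lemma \ref{tailstep} with $s=10^{-4},10^{-7},\dots$, until we reach the last scale exceeding $2b/\delta$. There are $O(\log\tau)$ steps. They multiply $A$ by at most $\tau^C$ and divide $\Lambda$ by at most $\exp(C\log^2\tau)$. Hence
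\begin{equation}\label{tail2}
|Tu(x)|\le h^{-1}\Big(\sup_{B(x,\delta^2b)}|u|+e^{-h^{-4}}\sup_{B_{10}}|u|\Big),\qquad x\in B(x_0,4b).
\end{equation}

Let $b\le|x-x_0|\le2b$. There $\exp(-\delta t_n-\delta^3)\ge\mu(x)+\delta^2/20$, so $T$ is $s$-local at $x$ with $s=h^{\mu(x)+\delta^2/20}$. We claim that, for $u\in\cH$,
\begin{equation}\label{shell}
|u|\le e^{(|\cdot-x|/3s)^p}\ \text{on }B(x,3\delta^2b),\quad \sup|u|\le e^{h^{-4}}\qquad\Longrightarrow\qquad|Tu(x)|\le h^{-C}.
\end{equation}
Use \eqref{runge} with this $s$, with $R=2\delta^2b$, and with a cutoff supported in $B(x,3\delta^2b)$. Since $2^p-1>1$, we get $\|\cA u\|_{x,s}\le h^{-C}$, and $|u-\cA u|\le h^{-C}$ on $B(x,\delta^2b)$. Now apply $s$-locality to $\cA u$ and \eqref{tail2} to $u-\cA u$.

\emph{Step 2: a polynomial bound at a smaller scale.} By \eqref{old}, $T$ is $h^{1-10\delta}$-local on $B(x_0,8b)$. Proposition \ref{propB}(a) with $r=h^{1-11\delta}$ then verifies the hypothesis of Proposition \ref{propA}. Take $x_1,u,\phi,w$ as in that proposition.

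Let $\cA$ now be the operator \eqref{runge} centred at $x_0$, with $R=\frac94b$ and $s^{-p}=h^{-3}$, and with cutoff supported in $B(x_0,\frac52b)$. It does not depend on $x$. Hence $Y(x,x')=T[\cA w(x,\cdot)](x')$ satisfies
\[
\hat D^t_xY=\phi(x)\otimes T\cA u(x'),\qquad \hat D_{x'}Y=0 .
\]
By interior estimates, $Y$ is locally in $W^{1,q}_x(W^{1,q}_{x'})$. Contracting $Y(x,x)$ with the leading coefficients of $\hat D$ therefore gives a vector field whose divergence is $-\phi\cdot T\cA u$. Integrating against a cutoff, we find
\[
\Big|\int\phi\cdot T\cA u\Big|\le C\sup_{b\le|x-x_0|\le2b}|Y(x,x)| .
\]
For these $x$, the function $\cA w(x,\cdot)$ differs from $w(x,\cdot)$ by at most $1$ on $B(x_0,2.1b)$, and it is bounded by $\exp(Ch^{-3})$. By \eqref{wbound} and \eqref{shell}, the right side is at most $h^{-C}$. As $\phi$ is arbitrary, an interior estimate gives $|T\cA u(x_1)|\le h^{-C}$. Finally, \eqref{tail2} bounds $T(u-\cA u)(x_1)$. We have proved that
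\begin{equation}\label{poly}
\cN(\cdot,\rho_1)\le h^{-C_1}\quad\text{on }B:=B(x_0,\delta^{3/2}b),\qquad C_1=C_1(n).
\end{equation}

\emph{Step 3: smallness.} Put $r_1=h^{1+3\delta^3}$ and $r_2=h^{1+2\delta^3}$. By \eqref{old}, $T$ is $r_0$-local on $B$ with $r_0=h^{1-2\delta^{5/2}}$. Apply Lemma \ref{taylor} at the scale $r_1$, with $M=\lceil50(C_1+1)/\delta^2\rceil$. It gives
\[
\cN(x,r_1)\le C(r_0/r_1)^M\cN(x,r_0)+C(\rho_1/r_1)^M\cN(x,\rho_1)\le h^{4/5},\qquad x\in B,
\]
because $M\delta^{5/2}$ is small. By Proposition \ref{propB}(a), $|f|\le Cr_1^\theta\le\ve r_2$ on $\frac12B$.

We may now apply Proposition \ref{propB}(b) on $\frac12B$ at the scale $r_2$. Choose $B'$ inside $\{t_n\le-\delta^{3/2}/16\}$. There $T$ is $h^{1+\delta^{5/2}/20}$-local, by \eqref{old}. Therefore
\[
\cN(x_0,r_2)\le Ch^{\frac9{10}(1+\delta^{5/2}/20)}+Cr_2^\theta\le r_2^{9/10}.
\]
Since $1+2\delta^3\ge e^{\delta^3}$, the lemma follows.
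\end{proof}

\begin{proof}[Proof of Theorem \ref{localthm}]
For real $k\ge1$, let $\psi_k(t)=1/(t-3)$ for $t\ge3+1/k$, continued to the left along its tangent line. Put $v_k=v_0+A\psi_k$. If $A$ and then $v_0$ are large, every $v_k$ satisfies the conditions on $v$ in Lemma \ref{step}. The functions $v_k$ depend continuously on $k$ in the uniform norm on $[\frac12,5]$, and they all agree on $[4,5]$.

Choose $\rho_0$ so small that the locality hypothesis of Lemma \ref{step} holds for $v_1$. This hypothesis is automatic on $\overline{B_1}$. So if it holds for $v_k$, the lemma gives it for every $v_{k'}\le v_k+\delta^3$. Hence it holds for all $k$. Since $v_k\to\infty$ on $[\frac12,3]$, we conclude that $Tu=u$ on $B_3$, which is a neighbourhood of $x^*=2e_n$. By Proposition \ref{transfer}(c), $u_2\circ\Xi=Ju_1$ there for all source pairs. Lemma \ref{equiv} completes the proof.
\end{proof}

\appendix

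\section{Weighted solvability on the product}\label{app:A}

We prove Proposition \ref{propA}. Put $\beta=\sigma/200$, and fix $\alpha=\alpha(n)$ with $\delta\ll\alpha\ll\sigma$. Dilate so that $x_0=0$ and $b=1$. Lengths change by a factor of at most $\tau$, which is absorbed in the powers of $h$ below. Multiply $f$ by a cutoff that equals $1$ on $B_{11/4}$ and has compact support in $B_3$. This preserves the bounds on $f$ up to a constant.

\subsection{A negatively curved metric}

Let $g_\ell$ be the convolution of $g$ with an even mollifier at the scale $\ell=h^{2/3}$. By \eqref{LL},
\[
|g-g_\ell|\le h^{5/4},\qquad |\p g_\ell|\le C\ve,\qquad |\p^{2+j}g_\ell|\le C_j\ve\tau\ell^{-j}.
\]
On $X=B_3$ put
\[
\varrho=1-|x|^2/9,\qquad \rho=h^\mu\varrho,\qquad \tilde g=\rho^{-2}g_\ell,\qquad \kappa=h^{2\mu}(\tau\varrho^2+\tau^{-1}).
\]
The metric $\tilde g$ is complete. Its sectional curvature on a plane $\pi$ is given by
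\[
-\frac{\tilde K(\pi)}{\rho^2}=-K_{g_\ell}(\pi)+\tau\tr_\pi\mu''-\frac{\tr_\pi\varrho''}\varrho+\frac{|\nabla^\pi\varrho|^2}{\varrho^2}+\Big|\tau\nabla^\perp\mu-\frac{\nabla^\perp\varrho}\varrho\Big|^2 .
\]
The right side refers to $g_\ell$, and $\perp$ denotes the component normal to $\pi$. We have
\[
K_{g_\ell}=O(\ve\tau),\quad -\tr_\pi\varrho''\ge\tfrac13,\quad \nabla\mu=-\delta e_n+O(\delta^2),\quad
\tr_\pi\mu''=\tfrac{\delta^2}4(1-3|e_n^\perp|^2)+O(\ve).
\]
If $1/\varrho\ge6\delta^2\tau$, the third term dominates the first two. Otherwise, the second term is at least $\delta^2\tau/20$ when $|e_n^\perp|\le\frac12$, and the last is at least $\delta^2\tau^2/10$ when $|e_n^\perp|\ge\frac12$. If $1/\varrho\ge\tau$, the last two terms together exceed $c/\varrho^2$. Thus $\tilde K\le-c\kappa$, and $(X,\tilde g)$ is a Cartan--Hadamard manifold.

From now on, norms, derivatives and integrals refer to $\tilde g$. Direct differentiation gives
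\begin{equation}\label{curv}
\begin{gathered}
h^{2+C\delta}\le\kappa\le h^{2-C\delta},\qquad \rho^2\le\kappa/\tau,\qquad |\nabla^j\mathrm{Rm}|\le C_jh^{2+j/3-C\delta},\\
|\nabla\log\rho|+|\nabla\log\kappa|+|\nabla^2\log\kappa|\le h^{1-C\delta}.
\end{gathered}
\end{equation}
The formula for scalar curvature under a conformal change shows that $Z=-\nabla\log\rho$ satisfies
\begin{equation}\label{divZ}
\dv Z=\frac{\rho^2\mathrm{Scal}_{g_\ell}-\mathrm{Scal}_{\tilde g}}{2(n-1)}+\frac{n-2}2|Z|^2\ge c\kappa+\tfrac12|Z|^2 .
\end{equation}

On $X\times X$, let $d$ be the distance and $\Phi_0=d^2/2$. Let $\Pi$ denote parallel transport between the two points, and let $\perp$ now mean orthogonal to the geodesic joining them. With subscripts for the factors, put
\[
\nabla^-=(\nabla_1,-\nabla_2),\quad \Box=\Delta_1-\Delta_2,\quad H=\nabla_1+\Pi\nabla_2,\quad Y_+=\nabla\Phi_0,\quad Y_-=\nabla^-\Phi_0 .
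\]
Both vector fields move the two points along their geodesic. Computing in arclength, we find
\begin{equation}\label{fields}
Hd=0,\qquad Y_-d=0,\qquad Y_+d=2d,\qquad [Y_-,Y_+]=-2Y_-,\qquad |Y_-m|\le d\,|Hm| .
\end{equation}
For $d\le3h^{\alpha-1}$, the second variation formula and Jacobi field comparison give
\begin{equation}\label{hess}
\Phi_0''(v,v)\ge|v_1-\Pi v_2|^2+c\kappa d^2|v^\perp|^2,\qquad |\nabla_i^2\Phi_0-\tilde g|\le h^{2-C\delta}d^2 .
\end{equation}
In the same region,
\begin{equation}\label{higher}
|\nabla^4\Phi_0|\le h^{2-C\delta}\ip d^2,\qquad |\nabla^5\Phi_0|\le h^{7/3-C\delta}\ip d^2 .
\end{equation}
To see this, take $d_*=\max(d,h^{-1/3})$ as the unit of length, and make the Christoffel symbols vanish at the centre by a quadratic change of coordinates. Their derivatives of order $j$ are then at most $h^{2-C\delta}d_*^2(h^{1/3}d_*)^{(j-1)_+}$. Differentiating the two-point problem for the geodesic equation gives the same bounds for the deviation of the end velocities from their flat values. These velocities are $\mp\nabla_i\Phi_0$, and \eqref{higher} follows.

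We also use that $\nabla^3\Phi_0$ vanishes on the diagonal, and that $\Box\Phi_0$ vanishes there to third order. The latter follows from $\Delta_i\Phi_0=n-\frac13\mathrm{Ric}(\nabla_i\Phi_0,\nabla_i\Phi_0)+O(d^3)$.

\subsection{The estimate for two Laplacians}

Our weight is $\Phi=F(d)$. Here $F$ is smooth, convex and increasing, equals $\ip d^p/p$ for $d\le h^{-1-\alpha}$, and is affine for $d\ge2h^{-1-\alpha}$, with $|F^{(j+1)}|\le C_jF'/d^j$ for $d\ge1$. Put $\omega=\ip{F'(d)}$, which is a bounded function, and $P_i=e^\Phi\Delta_ie^{-\Phi}$. For $U=(U^1,U^2)$ define
\[
\cD U=\big(P_1U^1+P_2U^2,\ P_2^*U^1-P_1^*U^2\big).
\]
The sum and the difference of the two components have principal part $\Delta U$ plus a skew matrix times $\Box U$. So Lemma \ref{split} applies to $\cD$. Write
\[
a=\ip d^{-\sigma},\qquad \Sigma=\{d\le h^{-1/20}\},\qquad \mathsf n(U)=\big\|\sqrt\kappa\,\omega|U|_1\big\|_{L^2(\Sigma)} .
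\]

\begin{lemma}\label{model}
For all $U\in H^1(X\times X)$,
\begin{equation}\label{est}
\mathsf n(U)+h^{1-4\beta}\big\|\omega|U|_1\big\|_{L^2(\Sigma^c)}+\|\sqrt a\,HU\|_{L^2(d\le h^{\alpha-1})}\le C\|\cD U\|_* .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{split}, it is enough to prove this with $\|\cD U\|$ on the right. Since $X$ has bounded geometry and $\omega$ is bounded, we may take $U$ smooth with compact support. We may also take it real.

\emph{Step 1: $U$ is supported in $\{d\le3h^{\alpha-1}\}$.} Write $U=(s+m,s-m)$ and $P_\pm=P_1\pm P_2=S_\pm+T_\pm$. The symmetric and antisymmetric parts are
\[
S_+=\Delta+2a^2d^2,\qquad S_-=\Box,\qquad T_\pm=-2aY_\pm-\dv(aY_\pm).
\]
Expanding $\|\cD U\|^2=\|P_+s+P_-m\|^2+\|P_+^*m-P_-^*s\|^2$, we get
\begin{equation}\label{bochner}
\|\cD U\|^2=\sum_\pm\big(\|P_\pm^*s\|^2+\|P_\pm^*m\|^2\big)+I_s+I_m+2\ip{[P_+^*,P_-]m,s},
\end{equation}
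where
\begin{align*}
I_s&=2\ip{[S_+,T_+]s,s}=\int8\Phi''(\nabla s,\nabla s)+\big(8\Phi''(\nabla\Phi,\nabla\Phi)-2\Delta^2\Phi\big)s^2,\\
I_m&=2\ip{[S_-,T_-]m,m}=\int8\Phi''(\nabla^-m,\nabla^-m)-2(\Box^2\Phi)\,m^2 .
\end{align*}
We want to control $E_s=\int a|s|_1^2$ and $E_m=\int a\kappa\ip d^2|m|_1^2$. Note that
\[
\Phi''=a\Phi_0''+\dot a\,d\Phi_0\otimes d\Phi_0,\qquad \dot a=-\sigma a\ip d^{-2}.
\]
Below, $o(1)$ refers to $h\to0$, and the constants multiplying $\sigma$ depend only on $n$.

By \eqref{fields} we have $\Box\Phi=a\Box\Phi_0$ and
\[
\Box^2\Phi=a\Box^2\Phi_0+2\dot a\,Y_-\Box\Phi_0+\dot a(\Box\Phi_0)^2 .
\]
As $\Box\Phi_0$ vanishes to third order, \eqref{hess} and \eqref{higher} give $|\Box^2\Phi|\le ah^{7/3-C\delta}\ip d^3$. Hence
\begin{equation}\label{Im}
I_m\ge7\int a|Hm|^2+c\int a\kappa d^2|\nabla^\perp m|^2-o(1)E_m .
\end{equation}
Similarly $|\Delta^2\Phi|\le C\sigma a^2+ah^{2-C\delta}\ip d^2$, so that
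\begin{equation}\label{Is}
I_s\ge I_s^0-(C\sigma+o(1))E_s,\qquad I^0_s=\int8a|\nabla_1s-\Pi\nabla_2s|^2+32a^3d^2s^2 .
\end{equation}
Integrating $\dv(a^2Y_+)\ge(2n-C\sigma)a^2$ against $s^2$ gives
\begin{equation}\label{unc}
I_s^0\ge(32n-C\sigma)\|as\|^2 .
\end{equation}

For the last term of \eqref{bochner}, the relation $[P_+,P_-]=0$ gives $[P_+^*,P_-]=2[\Box,T_+]+2[T_-,T_+]$. By \eqref{fields}, $[T_-,T_+]=4(a+\dot ad^2)T_-$. Integration by parts gives
\[
\ip{[\Box,T_+]m,s}=\int2\Phi''(\nabla^-m,\nabla s)+2\Phi''(\nabla m,\nabla^-s)-(\Delta\Box\Phi)\,ms .
\]
The mixed blocks of $\Phi_0''$ cancel in this expression. By \eqref{hess} and \eqref{higher}, it equals
\[
\int4a\ip{\nabla^-m,\nabla s}+2\dot a\,(Y_-m\,Y_+s+Y_+m\,Y_-s)
\]
up to an error bounded by $h^{2-C\delta}\int a\ip d^2|m|_1|s|_1\le h^{\alpha-C\delta}(E_m+E_s)$. In the term $Y_+m\,Y_-s$, integrate by parts twice, using \eqref{fields}, so that $m$ appears through $Y_-m$. The terms containing $\dv Y_-=\Box\Phi_0$ are errors of the size just given. We arrive at
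\begin{equation}\label{Icross}
2\ip{[P_+^*,P_-]m,s}=-16\ip{P_-^*m,as}+O(\sigma)\int a|Hm||s|_1+o(1)(E_m+E_s).
\end{equation}

The first term in \eqref{Icross} is at least $-\|P_-^*m\|^2-64\|as\|^2$. Since $n\ge3$, we have $64<32n$, so \eqref{unc} absorbs $64\|as\|^2$ and leaves a fixed fraction of $I_s^0$. Pairing $P_+^*s$ with $as$ gives $E_s\le C(I_s^0+\|P_+^*s\|^2)$. For small $\sigma$, formulas \eqref{bochner}--\eqref{Icross} therefore yield
\begin{equation}\label{E0}
E_0:=E_s+\|P_+^*m\|^2+\int a|Hm|^2+\int a\kappa d^2|\nabla^\perp m|^2\le C\|\cD U\|^2+o(1)E_m .
\end{equation}

It remains to show that $E_m\le CE_0$. The field $(Z,\Pi Z)$ annihilates $a$. Since $|\nabla\Pi|\le h^{2-C\delta}d$, its divergence is $\dv Z+o(\kappa)$. Integrating \eqref{divZ} against $am^2$ gives the Hardy inequality
\begin{equation}\label{hardy}
\int a\kappa m^2\le C\int a|Hm|^2 .
\end{equation}
Put $v=(\kappa/a)^{1/2}m$, so that $E_m\sim\|v\|_1^2$. Then
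\[
\|S_+v\|^2+\|T_+v\|^2=\|P_+^*v\|^2+\ip{[S_+,T_+]v,v}\le CE_0+C\big\||v|_1\big\|^2 .
\]
The term $T_+v$ controls $aY_+v$. The other components of $ad\,\nabla v$ are controlled by the last two terms of $E_0$, because $\kappa d^2\le1$. Moreover,
\[
\ip{S_+v,a^2d^2v}=2\|a^2d^2v\|^2-\|ad\,\nabla v\|^2+O(\|v\|^2),\qquad \ip{S_+v,v}=2\|adv\|^2-\|\nabla v\|^2 .
\]
Together these give $\|v\|_1^2\le CE_0+C\|v\|^2$. The part of $\|v\|^2$ where $d$ exceeds a large constant is absorbed on the left, and \eqref{hardy} bounds the rest. Hence $E_m\le CE_0$, and \eqref{E0} becomes
\begin{equation}\label{inner}
\big\|(\kappa/a)^{1/2}\omega|U|_1\big\|+\|\sqrt a\,HU\|\le C\|\cD U\| .
\end{equation}

\emph{Step 2: $U$ is supported in $\{d\ge h^{\alpha-1}\}$.} In this step we use the metric $h^2\tilde g$, and $\Lambda$ denotes various quantities of the form $h^{-C\alpha}$. The curvature lies in $[-\Lambda,-1/\Lambda]$, its derivative is at most $\Lambda h^{-2/3}$, and $d\ge1/\Lambda$.

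The Hessian $d''(v,v)$ is the minimum of the index form over normal fields with end values $v^\perp$. The index form is comparable, within factors $\Lambda$, to the squared $H^1$ norm along the geodesic. Hence $|v^\perp|^2/\Lambda\le d''(v,v)\le\Lambda|v|^2$. By convexity, geodesics with nearby endpoints stay equally near along their whole length. Transporting fields from one to the other and comparing the index forms shows that $d''$ has Lipschitz constant $\Lambda h^{-2/3}$, whatever the length.

Suppose first that $U$ is supported in a ball of radius $h^{3/4}$. On this ball write $\Phi=\lambda\phi$, where $\lambda=h^{-p+O(\alpha)}$ is constant and $|d_i\phi|\sim1$. A complex null vector $\zeta$ satisfies $|\zeta^\perp|^2\ge|\zeta|^2/2$. Since $F$ is convex, it follows that
\begin{equation}\label{levi}
\phi''(\zeta,\bar\zeta)\ge|\zeta|^2/\Lambda\qquad\text{for every pair }\zeta=(\zeta_1,\zeta_2)\text{ of null vectors.}
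\end{equation}
In normal coordinates, let $\mathsf P_j$ and $\bar{\mathsf P}_j$ be the operators with symbols $p_j=\zeta_j\cdot\zeta_j$ and $\bar p_j$, where $\zeta_j=\xi_j+i\lambda\,d_j\phi$. They differ from $-P_j$ and $-P_j^*$ by terms of size $\Lambda|U|_1$. The corresponding version of $\|\cD U\|^2$ equals
\[
\sum_{j,k}\|\bar{\mathsf P}_kU^j\|^2+\sum_{j,k}\Big(\ip{\mathsf P_jU^j,\mathsf P_kU^k}-\ip{\bar{\mathsf P}_kU^j,\bar{\mathsf P}_jU^k}\Big).
\]
Integration by parts, as in \cite[\S8.2]{H63}, turns the second sum into a quadratic form of total degree three in $(\xi,\lambda)$. Its coefficients involve at most two derivatives of $\phi$ and one of the metric. On the set $p_1=p_2=0$, its matrix symbol is
\[
L_{jk}=\tfrac1i\{\bar p_k,p_j\}=8\lambda\,\phi''(\zeta_j,\bar\zeta_k),
\]
which is at least $\lambda^3/\Lambda$ by \eqref{levi}. Also, $|p_1|+|p_2|$ is at least $c(|\xi|+\lambda)$ times the distance from $\xi$ to that set. So for a suitable $K=h^{-C\alpha}\le\lambda$,
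\[
K\lambda^{-1}\big(|p_1|^2+|p_2|^2\big)+L\ge(\Lambda\lambda)^{-1}(|\xi|+\lambda)^4\qquad\text{for all }\xi .
\]
Freezing the coefficients at the centre of the ball makes a relative error $\Lambda h^{3/4-2/3}=o(1)$. Plancherel's theorem then gives $\lambda^{1/2}\||U|_1\|\le\Lambda\|\cD U\|$.

Since $\lambda^{1/2}/\Lambda\gg h^{-3/4}$, a partition of unity removes the restriction to a ball. Returning to $\tilde g$, we obtain
\begin{equation}\label{outer}
h^{1-\sigma/3}\|U\|_1\le\|\cD U\| .
\end{equation}

Finally, split a general $U$ by a cutoff at $d\sim h^{\alpha-1}$. The commutator is at most $h^{3/2}\|U\|_1$ and is absorbed. On $\Sigma^c$ we have $(\kappa/a)^{1/2}\ge h^{1-4\beta}$, so \eqref{inner} and \eqref{outer} give \eqref{est}.
\end{proof}

\subsection{Rough and oscillating coefficients}

Let $L_1=\hat D^tD^t$ act in $x$ and $L_2=D^2$ act in $y$, on different tensor factors. Put $\tilde L_i=-\rho^{(n+2)/2}L_i\rho^{-(n-2)/2}$, with $\rho$ evaluated at the $i$-th point. Define $\cD'$ like $\cD$, using the commuting operators $P_i'=e^\Phi\tilde L_i^*e^{-\Phi}$.

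\begin{lemma}\label{rough}
For all $U\in H^1(X\times X)$ we have $\|U\|_1\le h^{-2}\|\cD'U\|_*$.
\end{lemma}

\begin{proof}
Put $\mathsf n=\mathsf n(U)$ and $\mathsf M=\|\cD U\|_*$. By \eqref{est}, $\|U\|_1\le h^{-1-C\delta}\mathsf M$. Write $\cD'=\cD+\cF+\cG$, where $\cF$ is the conjugated contribution of $\p_j(a^jf^k\p_k)$ and its adjoint, with coefficients restricted to $\Sigma$. It is a finite sum of terms
\[
\dv(fV_1)+fV_0,\qquad \omega|V_1|+|V_0|\le C\,1_\Sigma\,\omega|U|_1 .
\]
Here $f$ stands for a matrix entry, and the $V_i$ are linear in $(U,\nabla U)$ with coefficients built from $a^j$, $\tilde g$ and $\nabla\Phi$.

The remainder $\cG$ consists of four kinds of terms.
\begin{itemize}
\item The first-order terms in \eqref{square} have coefficients $O(\rho)=O(\sqrt{\kappa/\tau})$.
\item The terms from $g-g_\ell$, the zeroth-order terms, and products of $f$ with $V$, $\p a^j$ or $\nabla\log\rho$ have coefficients $O(h^{5/4})$.
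\item The terms containing $f\,\p\Psi$ have coefficients of size $O(h^{3/2})$ in $L^q$ on unit balls. They are controlled by the Sobolev inequality.
\item The principal terms containing $f$ on $\Sigma^c$ have coefficients $O(h^{1-12\delta})$.
\end{itemize}
Thus \eqref{est} gives
\begin{equation}\label{FG}
\|\cG U\|_*\le C\tau^{-1/2}\mathsf n+h^{2\beta}\mathsf M,\qquad \|\cF U\|_*\le h^{-C\delta}\mathsf n,\qquad \mathsf M\le2\|\cD'U\|_*+h^{-C\delta}\mathsf n .
\end{equation}

We remove the loss $h^{-C\delta}$ by averaging. Let $(e_j)$ be the orthonormal frame given by $\tilde g^{-1/2}$. Let $\psi$ be a cutoff equal to $1$ on $[0,1]$ and vanishing beyond $2$. For $t\in B_1$ put
\[
\cZ_t=\psi(h^{1/2}d)\sum_jt_j\,\big(e_j(x),\Pi e_j(x)\big).
\]
Let $\Gamma_t$ be the flow of $\cZ_t$ at time $h^{-\beta}$, and let $\cS U=\int\chi(t)\,\Gamma_t^*U\,dt$. The flow preserves $d$, and hence $\Phi$, $\omega$ and $\Sigma$. On $\supp\cZ_t$, the Jacobi equation and \eqref{curv} give $|\nabla\Pi|+|\nabla^2\Pi|\le h^{4/3}$. Hence the first and second covariant derivatives of $\cZ_t$, regarded as vector fields, have the form
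\begin{equation}\label{form}
O(h^{1/2})H+O(h^{4/3})\nabla .
\end{equation}
In particular, $\Gamma_t^*$ is uniformly bounded for $\|\cdot\|_1$, for $\|\cdot\|_*$ and on $H^2$. We need three estimates.

First, $[\Delta_i,\cZ_t]=\dv\circ\,W_1+W_0$, with $W_0$ and $W_1$ of the form \eqref{form}. We have $H\Phi=0$, and $h^{1/2}\omega\le Ch^{\sigma/4}\sqrt a$ on $\supp\cZ_t$. So \eqref{est} gives $\|[\cD,\cZ_t]U\|_*\le Ch^{\sigma/4}\|\cD U\|_*$ for every $U$. Duhamel's formula and Gr\"onwall's inequality yield
\begin{equation}\label{av1}
\|\cD\cS U-\cS\cD U\|_*\le Ch^{\sigma/4-\beta}\,\mathsf M .
\end{equation}

Second, split $U=U_1+U_2$ by Lemma \ref{split}, so that $\|U_1\|_1+\|\cD U_2\|\le C\mathsf M$. By \eqref{est} and ellipticity, $\|U_2\|_{H^2}\le h^{-1-C\delta}\mathsf M$. The bound on $HU_2$ in \eqref{est} gives $\|\Gamma_t^*U_2-U_2\|\le h^{-\sigma}\mathsf M$ on $\{d\le2h^{-1/20}\}$. Interpolating between these bounds, and using $\omega\le Ch^{-1/20}$ on $\Sigma$, we get
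\begin{equation}\label{av2}
\big\|\omega|\Gamma_t^*U-U|_1\big\|_{L^2(\Sigma)}\le h^{-2/3}\mathsf M,\qquad\text{and so}\qquad \mathsf n(\cS U-U)\le h^{1/4}\mathsf M .
\end{equation}

Third, on $\Sigma$ the flow preserves the frames, the volume and the coefficients of the $V_i$ up to relative errors $O(h^{1/2})$. By \eqref{av2}, $\|\omega(\Gamma_t^*V_1-V_1)\|+\|\Gamma_t^*V_0-V_0\|\le Ch^{-2/3}\mathsf M$. So in $\cS\cF U$ we may let the average act on $f$ alone, with an error of at most $h^{1/4}\mathsf M$. Now $f$ depends only on $x$. Thus $\cS f$ is the integral of $f$ against a normalized bump of Euclidean radius comparable to $h^{-\beta}\rho$, with the corresponding bound on its gradient. Write $f=\chi_r*f+(f-\chi_r*f)$, and in the second term move the convolution onto the bump. This gives $|\cS f|\le Ch^{3/2}+h^{1+\beta-C\delta}$. Hence
\begin{equation}\label{av3}
\|\cS\cF U\|_*\le h^{\beta-C\delta}\,\mathsf M .
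\end{equation}

Apply \eqref{est} to $\cS U$. By \eqref{FG} and \eqref{av1}--\eqref{av3},
\[
\mathsf n\le C\|\cD'U\|_*+C\tau^{-1/2}\mathsf n+h^{\beta-C\delta}\mathsf M .
\]
Since $\delta\ll\beta$, the last inequality in \eqref{FG} now gives $\mathsf n\le C\|\cD'U\|_*$, and then $\mathsf M\le h^{-C\delta}\|\cD'U\|_*$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{propA}}

Lemma \ref{solve} gives $u'$ with $Du'=u$ and $\|u'\|_{x_1,\rho_1}\le h^{-C}$. We have $\mu(x_1)\ge1+\delta^2/20$, and $d(x,y)\ge c|x-y|/(\tau h^{\mu(x_1)})$ for $x\in\supp\phi$. So the growth of $u'$ is dominated by $e^{\Phi/2}$. Therefore
\[
G=e^{-\Phi}\rho(x)^{(n+2)/2}\rho(y)^{(n-2)/2}\,\phi(x)\otimes u'(y)
\]
satisfies $\|G\|\le h^{-C}$ and $P_2'^*G=0$.

Suppose first that all coefficients are smooth on $\overline{B_3}$. By Lemma \ref{rough} and the Hahn--Banach theorem, there are $w_1,w_2\in H^1$, with norms at most $h^{-C}$, such that
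\[
(P_1'^*w_1,\ P_2'^*w_1)+(P_2'w_2,\ -P_1'w_2)=(G,0).
\]
Let $U=(P_2'w_2,-P_1'w_2)$. Since $P_1'$ and $P_2'$ commute and $P_2'^*G=0$, we have $\cD'U=0$. Uniform elliptic regularity gives $U\in H^1$, so $U=0$ by Lemma \ref{rough}. Thus
\begin{equation}\label{w1}
P_1'^*w_1=G,\qquad P_2'^*w_1=0,\qquad \|w_1\|_{H^1}\le h^{-C}.
\end{equation}

In general, mollify $a^j$, $V$, $f$ and the zeroth-order coefficient of $\hat D-D$, keeping $h$ fixed. The bounds used in Lemma \ref{rough} are preserved. Replace $u'$ by the solution of the mollified equation $D^2u'=0$ on $B_4$ with the same boundary values. This Dirichlet problem is uniformly coercive, so its solutions converge to $u'$ in $H^1$. A weak limit gives \eqref{w1} for the original coefficients.

Finally, put $w'=-(\rho(x)\rho(y))^{-(n-2)/2}e^\Phi w_1$ and $w=D_x^tD_yw'$. Then $L_1w'=\phi\otimes u'$ and $L_2w'=0$, so $\hat D_x^tw=\phi\otimes u$ and $D_yw=0$. On Euclidean balls of radius $h^2$ in $B_{11/4}\times B_{11/4}$, the weight $\Phi$ varies by a bounded amount. Interior estimates in each variable give $|w|\le h^{-C}e^\Phi$ for $1\le|x|\le2$ and $|y|\le\frac52$. In this region $\Phi\le h^{-p-C\delta}$. If also $|x-y|\le3\delta^2$, then $d(x,y)\le C|x-y|h^{-\mu(x)-C\delta^3}$. Undoing the dilation gives both bounds in Proposition \ref{propA}. \qed

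\section{Transfer operators of almost finite order}\label{app:B}

We prove Proposition \ref{propB}. Its hypothesis says that, at the scale $r$, the operator $T-1$ is essentially a differential operator of bounded order. We show that its coefficients satisfy a system of finite type.

\subsection{The equations for the coefficients}

Put $\mathsf N=\sup_B\cN(\cdot,r)$, and use Lemma \ref{taylor} with $M=\lceil2\delta^{-4}\rceil$. For $\zeta$ in the null cone $\{\zeta\in\C^n:\zeta\cdot\zeta=0\}$, let
\[
P_k^\zeta(z)=\gamma(\zeta)\frac{(\zeta\cdot z)^k}{k!},\qquad e_k(x,\zeta)=\big((T-1)R_xP_k^\zeta\big)(x).
\]
Thus $e_k(x)$ lies in the space $\cV_k$ of matrix-valued homogeneous polynomials of degree $k+1$ on the cone. Powers of null linear forms span the harmonic polynomials, and $\gamma_j\p_j$ maps those of degree $k+1$ onto $\cP_k$. So the columns of the $P_k^\zeta$ span $\cP_k$. Lemma \ref{taylor}, with $s=h^{\delta^3}r$, gives on $B$
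\begin{equation}\label{B1}
|e_k|\le C\mathsf N,\qquad |e_M|\le h^{10},\qquad \cN(x,r)\le C\max_{k<M}|e_k(x)|+Ch^{10}.
\end{equation}

Let $\cB_k\subset\cV_k$ consist of the products of $\gamma(\zeta)$ with \emph{real} scalar forms of degree $k$. In the norm $\|\cdot\|_{x,r}$ we have
\[
\Psi\Psi(x)^{-1}=1+O(r^\theta),\qquad \Psi\,\frac{U_j-U_j(x)}r=\Psi(x)\,dU_j(x)\frac{y-x}r+O(r^\theta).
\]
So \eqref{gauge} implies
\begin{equation}\label{B2}
|e_0(x)|+|l_x(e_1(x))|\le Cr^\theta\mathsf N ,
\end{equation}
where $l_x$ is a real-linear map into $\R^n$ which is $C^\theta$ in $x$. Up to $O(\ve)$, it evaluates $e_1$ on the $Z_j$ and takes real traces. By \eqref{Zj}, it is uniformly invertible on $\cB_1$. Hence $e_1$ is controlled by its class modulo $\cB_1$.

Fix $x'\in B$ at distance at least $Cr$ from $\p B$, and work on the cell $|z|\le3$, where $z=g(x')^{1/2}(x-x')/r$. Let $F$ bound $|f|$ on the doubled cell, and put
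\[
\eta=(\ve r+F)(\mathsf N+F)+Fr^\theta+h^{10}.
\]
The functions $v_k=(T-1)R_{x'}P_k^\zeta$ are $O(\mathsf N)$ and satisfy $\hat Dv_k=(D-\hat D)R_{x'}P_k^\zeta$. Hence, in the variable $z$,
\begin{equation}\label{B3}
\|v_k\|_{W^{1,q}}\le C(\mathsf N+F),\qquad \gamma(\p_z)v_k=-f(\zeta)P^\zeta_{k-1}+O_{L^2}(\eta),
\end{equation}
where $f(\zeta)=\sum_jf^j\,(g(x')^{1/2}\zeta)_j$. Lemma \ref{taylor}(a) and the binomial formula give
\begin{equation}\label{B4}
e_k=\sum_{j\le k}\frac{(-\zeta\cdot z)^j}{j!}\,v_{k-j}+O(\ve r\mathsf N).
\end{equation}
When tested against smooth functions on the cell, the $e_k$ therefore satisfy
\begin{equation}\label{B5}
\gamma(\p_z)e_k+\gamma(\zeta)e_{k-1}=-\delta_{k1}f(\zeta)\gamma(\zeta)+O(\eta),\qquad 1\le k\le M .
\end{equation}

The function $f(\zeta)\gamma(\zeta)$ on the cone determines $f$. Indeed, $f^n=0$ means that $f(\nu)=0$ for a real unit vector $\nu$. For real $\xi\perp\nu$, the values at $\zeta=\xi\pm i|\xi|\nu$ differ by $2i|\xi|f(\xi)\gamma(\nu)$. Since $f$ varies by $O(r^\theta)$ on a cell, the case $k=1$ of \eqref{B5} shows that we may take $F=C(\mathsf N+r^\theta)$. Then
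\begin{equation}\label{eta}
\eta\le Ch^{8/5}.
\end{equation}

Next we use that $\hat D$ comes from a Dirac operator. There is a matrix $\hat b(\zeta)$, linear in $\zeta$ and bounded, with
\[
\hat b(\zeta)\big(\gamma(\zeta)+f(\zeta)\big)=-\zeta\cdot\zeta-q_0(\zeta),
\]
where $q_0$ is a real trace-free quadratic form. Multiplying on the right by $\gamma(\zeta)$ gives $\hat bf\gamma=-q_0\gamma$ on the cone. So $q_0=O(F)$, and then $\hat b=\gamma+O(F)$. Thus $\gamma f\gamma\in\cB_2+O(F^2)$. Apply $\gamma(\p_z)$ to equation $k+1$ of \eqref{B5}, apply $\gamma(\zeta)$ to equation $k$, and add. This gives, in the same weak sense,
\begin{equation}\label{B6}
2\,\zeta\cdot\p_ze_k+\Delta_ze_{k+1}=O(\eta),\qquad 1\le k<M,
\end{equation}
where the equation for $k=1$ is taken modulo $\cB_2$.

\subsection{Finite type and the conclusion}

Let $\bar e_1$ be the class of $e_1$ modulo $\cB_1$, and let $\bar e_k=e_k$ for $k\ge2$. We claim that the real-linear operator $\zeta\cdot\p$, acting on $\bar e_k$, has injective complexified symbol at every $\xi\in\C^n\setminus0$.

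For $n\ge3$ the cone is irreducible, so multiplication by $\zeta\cdot\xi$ is injective. This settles $k\ge2$, and also the subspace $i\cB_1$ of $\cV_1/\cB_1$, which is mapped into $i\cB_2$. On the quotient $\cV_1/(\cB_1+i\cB_1)$ the operator is complex-linear. Suppose that $(\zeta\cdot\xi)e=q_1(\zeta)\gamma(\zeta)$ with $q_1$ a complex quadratic form. Then $q_1/(\zeta\cdot\xi)$ is regular on the cone away from its vertex. The cone is normal for $n\ge3$, so this quotient is a linear form, and $e\in\cB_1+i\cB_1$. This proves the claim.

By the Nullstellensatz and Cramer's rule, as in \cite{Smith}, there is $m$ such that each derivative of $\bar e_k$ of order $m$ is a linear combination of derivatives of $\zeta\cdot\p\,\bar e_k$ of order $m-1$. We take $m\ge2$, and we take $\chi$ with vanishing moments of orders $1,\dots,m-1$.

Call $\phi$ a \emph{test function at scale $\ell$} if it is supported in a ball of radius $C\ell$, at distance at least $Cr$ from the complement of $B$, and $|\p^j\phi|\le C\ell^{-n-j}$ for $j$ up to a fixed large number. Let $\ell\ge r$. In \eqref{B6}, replacing the frame at $x'$ by the frame at $x$ makes an error $O(\ve r\mathsf N)$. We can then sum over a partition into cells. Freezing the frame at a point of $\supp\phi$ makes another error of the same size. Thus, in the variable $x$ and with frozen coefficients,
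\[
\big|\ip{2\,\zeta\cdot\p\,\bar e_k+r\Delta\bar e_{k+1},\ \phi}\big|\le C\eta/r .
\]
Start from $|e_M|\le\eta$, and use $r/\ell\le1$. Downward induction on $k$ gives
\begin{equation}\label{B7}
|\ip{\p^m\bar e_k,\phi}|\le C\ell^{1-m}\eta/r,\qquad 1\le k<M .
\end{equation}
If a test function at scale $\ell$ has vanishing moments of all orders less than $m$, it is a sum of terms $\ell^m\p^m\phi'$. Here the $\phi'$ are test functions supported near the convex hull of its support. By \eqref{B7},
\begin{equation}\label{B8}
|\ip{\bar e_k,\phi}|\le C\ell\,\eta/r\qquad\text{for such }\phi .
\end{equation}

\emph{Proof of (a).} Apply \eqref{B8} to $\ell\,\p(\chi_\ell-\chi_{2\ell})$, for dyadic $\ell$ between $r$ and $c\tau^{-2}$. Summing, we obtain on $\frac12B$
\[
r\,|\p(\chi_r*\bar e_1)|\le C\tau\eta+Cr\tau^2\mathsf N .
\]
By \eqref{B2}, the same bound holds for $e_1$, with an additional term $Cr^\theta\mathsf N$. Now \eqref{B5} with $k=1$, together with \eqref{B2} and \eqref{eta}, gives $|\chi_r*f|\le C\tau h^{8/5}\le h^{3/2}$. Since $f$ is bounded in $C^\theta$, it follows that $|f|\le Cr^\theta$.

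\emph{Proof of (b).} Here we may take $F=\ve r$, so that $\eta/r\le C\ve\mathsf N+Cr^\theta$. Let $x\in B$ have distance at least $Cr$ from $\p B$, and let $K$ be a large constant. Choose test functions $\phi_\ell$, at dyadic scales from $r/K$ up to the radius of $B$, each of which reproduces the value at $x$ of every polynomial of degree less than $m$. We take the first centred at $x$, the last supported in $B'$, and each within distance $C\ell$ of $x$. This is possible by moving the supports towards the centre of $B$ as $\ell$ grows. Summing \eqref{B8} over the differences $\phi_\ell-\phi_{2\ell}$, we find
\[
|\ip{\bar e_k,\phi_{r/K}}|\le C\sup_{B'}\cN(\cdot,r)+C_K\,\eta/r .
\]
By \eqref{B3}, \eqref{B4} and Morrey's inequality, this average differs from $\bar e_k(x)$ by at most $CK^{-1/2}(\mathsf N+F)+C\ve r\mathsf N$. Choose $K$ large and then $\ve$ small. With \eqref{B1} and \eqref{B2} we obtain
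\[
\cN(x,r)\le\tfrac12\sup_B\cN(\cdot,r)+C\sup_{B'}\cN(\cdot,r)+Cr^\theta .
\]
The same inequality holds for every concentric ball between $\frac34B$ and $B$. Iterate it $\lceil\tau^2\rceil$ times. The radius shrinks by only $O(r\tau^2)$, and the first term on the right becomes smaller than $r$. This proves (b). \qed

\end{document}
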